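\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\Id}{\operatorname{Ideal}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\ii}{\mathrm i}
\renewcommand{\epsilon}{\varepsilon}

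\title{Pureness and weakly selfless cp maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A separable unital C*-algebra admits a weakly selfless unital completely positive map preserving approximate units of ideals if and only if it is pure and its $2$-quasitraces are traces. Consequently, these two properties together pass to minimal tensor products with exact C*-algebras.
\end{abstract}
\maketitle

\section{Introduction}

A unital completely positive (ucp) map $\phi\colon A\to A$ is \emph{weakly selfless} if the C*-algebra generated by $A$ and an infinite free family of $A$-valued semicircular elements of covariance $\phi$ maps into an ultrapower of $A$ by a *-homomorphism fixing $A$. This notion comes from \cite{GJKEPR} and extends Robert's selflessness of states \cite{selfless}. For states, selflessness is known to be equivalent to regularity. In the nontracial case it amounts to being simple and purely infinite \cite{selfless,Gould,Ozawa}. In the tracial case it amounts to being simple, infinite dimensional and monotracial, with strict comparison \cite{selfless,selfless2}.

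For ucp maps, one direction was proved by Gould and Robert \cite[Theorem~1.1]{GR}. If $A$ has a weakly selfless ucp map that sends approximate units of each ideal to approximate units of that ideal, then $A$ is pure and its $2$-quasitraces are traces. Here pureness means almost unperforation and almost divisibility of $\Cu(A)$. We prove the converse for separable algebras, with no restriction on the ideals or the traces.

\begin{theorem}\label{thm:main}
The following are equivalent for a separable unital C*-algebra $A$.
\begin{enumerate}[(i)]
\item $A$ is pure and its lower semicontinuous $[0,\infty]$-valued $2$-quasitraces are traces.
\item Some weakly selfless ucp map $A\to A$ preserves approximate units of ideals.
\item Every diagonal ucp map $A\to A$ preserving approximate units of ideals is weakly selfless.
\end{enumerate}
\end{theorem}

Diagonal maps (Definition~\ref{def:diagonal}) are certain nuclear, approximately inner maps. Every separable unital C*-algebra has one that preserves approximate units of ideals. Combining the theorem with \cite{Thiel}, a separable simple unital C*-algebra has a weakly selfless ucp map exactly when it is infinite dimensional and has strict comparison by traces.

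The condition on approximate units cannot be deleted from (ii).

\begin{proposition}\label{prop:example}
For every separable C*-algebra $D$, the algebra $D\otimes\cK$ is an ideal in a separable unital C*-algebra that has a weakly selfless ucp map.
\end{proposition}

For $D=\C$ this algebra is not pure. If $D$ has a $2$-quasitrace that is not a trace, as in \cite{OAIq}, then so does the larger algebra (extend by $\infty$ off the ideal).

It is an open question whether $A\otimes B$ is pure whenever $A$ is. Seth and Vilalta \cite{SV} proved this when $B$ is a unital separable ASH algebra and $A$ is simple or has only stably finite quotients. Gould and Robert proved it when $A$ is selfless and $B$ is exact, and when $A$ is exact and completely selfless \cite[Corollary~1.2]{GR}. In their results $A$ is simple with at most one tracial state. For $A$ purely infinite and $B$ exact it follows from \cite{OAI,KS}. Using both directions of Theorem~\ref{thm:main} we obtain the following.

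\begin{corollary}\label{cor:tensor}
Let $A$ be a pure C*-algebra whose lower semicontinuous $2$-quasitraces are traces, and let $B$ be an exact C*-algebra. Then $A\otimes_{\min}B$ is pure and its lower semicontinuous $2$-quasitraces are traces. In particular, the minimal tensor product of two exact C*-algebras is pure as soon as one of them is.
\end{corollary}

No unit, separability or simplicity is assumed here. The last sentence uses that quasitraces on exact algebras are traces \cite{Haagerup,BK}. We do not settle the tensor product question when $B$ is not exact or when $A$ has quasitraces that are not traces. Nor do we decide whether the map in (ii) can always be chosen selfless.

The plan of the proof of (i)$\Rightarrow$(iii) is that of Robert's proof in the monotracial case \cite{selfless2}. One finds semicircular elements up to a tracially negligible error, lifts a relative cone to the ultrapower, and repairs the error with creation operators. Two of his ingredients are unavailable here.

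The first is Popa's free independence theorem \cite{Popa}, which concerns a single trace. In Section~\ref{sec:tracial} we build the semicircular elements for all traces at once, bounded or not, as sums of many small increments. The increments come from a Lyapunov-type lemma in the spirit of Popa's incremental patching. (For the related real rank zero theorem for tracially complete algebras, see \cite{EHSSTW}.) The sums are controlled by following a resolvent along characteristics, as is done for random matrices in \cite{vSW}.

The second is simplicity, which allows one excising element to absorb the whole error. We need many such elements, and they must be made almost orthogonal without losing ideals. For purely infinite algebras this is the main step in the proof that pure infiniteness implies strong pure infiniteness \cite{OAI}. Section~\ref{sec:separation} extends it to algebras satisfying (i). The graph construction, the use of a scaling element and the passage to a product are taken from \cite{OAI}. What we add is the treatment of traces.

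\section{Preliminaries}

We fix a free ultrafilter $\cU$ on $\N$. The \emph{$\epsilon$-test} is Kirchberg's \cite[Lemma~A.1]{Kirchberg}: countably many conditions on a bounded sequence that can be met approximately along $\cU$ can be met exactly. Approximate units consist of positive contractions.

For $b\in B_+$ we write $\her(b)=\overline{bBb}$, and $p_b\in B^{**}$ is the support projection of $b$. A \emph{ramp} of $b$ is an element $f(b)$, where $f$ is continuous, nondecreasing, zero at $0$ and eventually equal to $1$. For $r>0$, the set of primitive ideals $P$ with $\|b+P\|>r$ is open, and the set with $\|b+P\|\ge r$ is compact.

If $A$ is separable, we fix a countable set $\Sigma$ of positive contractions such that every positive contraction $g$ is a limit of elements $k\in\Sigma$ with $k\precsim g$. The cut-downs $(b-1/m)_+$ of a dense sequence of positive contractions will do.

\subsection{Semicircular families}
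Let $\phi\colon A\to A$ be ucp. The Toeplitz--Pimsner algebra $\cT$ of infinitely many copies of its KSGNS correspondence is the universal unital C*-algebra generated by $A$ and elements $\ell_1,\ell_2,\dots$ with
\begin{equation}\label{eq:toeplitz}
\ell_\mu^*a\ell_\nu=\delta_{\mu\nu}\phi(a),\qquad a\in A.
\end{equation}
It acts on the Fock module $\cF$, with vacuum expectation $E\colon\cT\to A$. Put $s_\nu=\ell_\nu+\ell_\nu^*$ and $C=C^*(A,s_1,s_2,\dots)$. Weak selflessness asks for a *-homomorphism from $C$ to an ultrapower of $A$ that fixes $A$. The vacuum vector is cyclic for $C$. See \cite{GJKEPR} for all this. We need two more facts.

First, if $\phi$ preserves approximate units of ideals, then
\begin{equation}\label{eq:ideals}
E(I)\subseteq I\quad\text{for every ideal $I$ of $C$}
\end{equation}
by \cite[Lemma~5.2]{GR}. Second, let $\sigma_1,\dots,\sigma_n\in M_r(\C)$ be selfadjoint contractions and let $\Lambda\in M_r(A)$ satisfy $\im\Lambda\ge\frac12$. Applying $E$ and $\phi$ entrywise, put
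\begin{equation}\label{eq:G}
G=E\Big(\big(\Lambda-\sum_\nu\sigma_\nu\otimes s_\nu\big)^{-1}\Big),\qquad
\Gamma=\sum_\nu\sigma_\nu\phi(G)\sigma_\nu .
\end{equation}
Then $\|G\|\le2$, $\im\Gamma\le0$ and $G=(\Lambda-\Gamma)^{-1}$; see \cite{HRS}.

\subsection{Pure C*-algebras}
Traces are lower semicontinuous and $[0,\infty]$-valued, and $d_\tau(a)=\lim_n\tau(a^{1/n})$. We call a C*-algebra $B$ \emph{pure by traces} if it satisfies condition (i) of Theorem~\ref{thm:main}. Equivalently \cite[Proposition~2.3]{GR}, $\Cu(B)$ is almost divisible and $B$ has strict comparison by traces: if $\gamma<1$ and $d_\tau(a)\le\gamma d_\tau(b)$ for all traces $\tau$, then $a\precsim b$.

In a pure C*-algebra, for every $x\in\Cu(B)$ and $n\in\N$ there is $y$ with $ny\le x\le(n+1)y$ \cite[Section~7.3]{APT}. We call this \emph{division}. It gives, for $a\in B_+$, $\epsilon>0$ and $n\ge1$, elements $v_0,\dots,v_n,h\in\her(a)$ with
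\begin{equation}\label{eq:slots}
v_i^*v_j=\delta_{ij}h,\qquad (a-\epsilon)_+\in\Id(h).
\end{equation}
Note that $v_1v_0^*$ has square zero and generates $\Id(h)$.

Pureness by traces passes to stabilizations, hereditary subalgebras and quotients. It also passes from $B$ to $\ell^\infty(B)$, and hence to $B^\cU$, because divisions and comparisons can be carried out coordinatewise. Indeed, $a\precsim(b-\delta)_+$ gives $(a-\epsilon)_+=x^*bx$ with $\|x\|^2\le\|a\|/\delta$. Moreover, by compactness of the cone of traces \cite{ERS}, if $d_\tau(a)\le\gamma d_\tau(b)$ for all $\tau$, then for $\gamma'>\gamma$ and $\epsilon>0$ there is $\delta>0$ with $d_\tau((a-\epsilon)_+)\le\gamma'd_\tau((b-\delta)_+)$ for all $\tau$.

For $c\in B_+$, let $T_c$ be the set of traces with $d_\tau(c)\le1$. A trace is a tracial linear functional on the algebraic ideal $\{x:d_\tau(x^*x)<\infty\}$, and there $|\tau(x)|\le\|x\|d_\tau(x^*x)$. A sequence $(\tau_n)$ in $T_c$ defines a limit trace $\tau(x)=\lim_\cU\tau_n(x_n)$ on those $x\in\ell^\infty(B)$ for which $d_{\tau_n}(x_n^*x_n)$ is bounded. We write $T_c^\cU$ for the set of these limit traces. Thus $\tau(x)=0$ for all $\tau\in T_c^\cU$ means that $\lim_\cU\sup_{\tau\in T_c}|\tau(x_n)|=0$.

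\begin{lemma}\label{lem:compare}
Let $B$ be pure by traces, let $\epsilon>0$, and let $a,b,c\in B_+$ with $\|a\|\le1$ and $a\precsim c^{\oplus K}$ for some $K$. If $d_\tau(a)\le d_\tau(b)+\epsilon$ on $T_c$, then there is $v\in\overline{bB}$ with $v^*v\le a$ and $\tau(a-v^*v)\le4\epsilon$ on $T_c$.
\end{lemma}

\begin{proof}
Division gives $z\in(B\otimes\cK)_+$ with $2\epsilon d_\tau(c)\le d_\tau(z)\le3\epsilon d_\tau(c)$ for all $\tau$. Then $(1+\epsilon/K)d_\tau(a)\le d_\tau(b\oplus z)$ for all $\tau$, trivially so when $d_\tau(c)=\infty$. Hence $a\precsim b\oplus z$. So $(a-\epsilon/K)_+=v^*v+w^*w$ with $v\in\overline{bB}$ and $w$ a contraction such that $ww^*\precsim z$. This $v$ works.
\end{proof}

\subsection{Diagonal maps}
Let $F$ be a finite subset of a unital C*-algebra $B$ and let $\lambda$ be a state. We say that $b\in B_+$ \emph{excises $\lambda$ on $(F,\epsilon)$} if $\|p_b(a-\lambda(a))p_b\|\le\epsilon$ for all $a\in F$. This property passes to positive elements of $\her(b)$. Part (i) of the next lemma is a form of the excision theorem of \cite{AAP}.

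\begin{lemma}\label{lem:excise}
Let $g\in B_+$, let $F\subseteq B$ be finite and let $\epsilon>0$.
\begin{enumerate}[(i)]
\item A pure state $\lambda$ with $\lambda(p_g)=1$ is excised on $(F,\epsilon)$ by some $b\in\her(g)_+$ with $\lambda(b)>0$.
\item The element $g$ is a norm limit of finite sums of elements of $\her(g)_+$, each of which excises some state on $(F,\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $F$ consists of selfadjoint contractions. Let $\delta>0$ be small and put $\mu=|F|\delta^2$. Suppose that $q\le p_g$ is a projection in $B^{**}$ and $\lambda$ is a state with $\|q(a-\lambda(a))q\|\le\delta$ for $a\in F$. Choose positive contractions $x_i\in\her(g)$ converging strongly to $q$, and set
$$
z_i=x_i^2-\sum_{a\in F}\big(x_i(a-\lambda(a))x_i\big)^2 .
$$
Let $f\colon\mathbb R\to[0,1]$ be continuous, zero below $1-2\mu$ and one above $1-\mu$. Then $f(z_i)\to q$ strongly. A unit vector $\xi$ under the support of $f(z_i)$ satisfies $\|(1-x_i)\xi\|^2\le2\mu$ and $\|x_i(a-\lambda(a))x_i\xi\|^2\le2\mu$. So $f(z_i)$ excises $\lambda$ on $(F,5\sqrt{2\mu})$, and we take $\delta$ so small that $5\sqrt{2\mu}\le\epsilon$.

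For (i), let $q$ be the support projection of $\lambda$. For (ii), note that any projection under $p_g$ is a finite sum of projections $q$ as above: decompose it by the spectral theorem for one compressed element of $F$ after another. So a selfadjoint functional on $\her(g)$ that is nonnegative on the excising elements is positive. Now apply the Hahn--Banach theorem.
\end{proof}

\begin{definition}\label{def:diagonal}
A ucp map $\phi\colon A\to A$ is \emph{diagonal} if for every finite $F\subseteq A$ and $\epsilon>0$ there are $g_1,\dots,g_J\in A_+$ and states $\lambda_1,\dots,\lambda_J$ such that $g_j$ excises $\lambda_j$ on $(F,\epsilon)$ and
$$
\Big\|\phi(a)-\sum_j\lambda_j(a)g_j\Big\|\le\epsilon,\qquad a\in F.
$$
\end{definition}

Such a map is a point-norm limit of maps $a\mapsto\sum_jg_j^{1/2}ag_j^{1/2}$, so it leaves ideals invariant.

\begin{proposition}\label{prop:exists}
Every separable unital C*-algebra $A$ has a diagonal ucp map preserving approximate units of ideals.
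\end{proposition}

\begin{proof}
List $\Sigma$ as $(x_n)$, with each element repeated infinitely often. Let $(F_n)$ be increasing finite sets with dense union in the unit ball; we enlarge them as we go. We construct finite families $\cG_n\subseteq A_+$ and states $\lambda_g$, for $g\in\cG_n$, such that
\begin{itemize}
\item $1-2^{-n}\le\sum_{g\in\cG_n}g\le1$;
\item $\lambda_g(p_g)=1$, and $g$ excises $\lambda_g$ on $(F_n,2^{-n})$.
\end{itemize}
Put $\phi_n(a)=\sum_{g\in\cG_n}\lambda_g(a)g$, and start with $\cG_0=\emptyset$.

Given $\cG_n$, adjoin to it the element $1-\phi_n(1)$, so that the family sums to $1$. Choose a positive contraction $e\in\Id(x_n)$ with
$$
\Big\|x_n\Big(1-\sum_gg^{1/2}eg^{1/2}\Big)x_n\Big\|<2^{-n}.
$$
Replace each $g$ by the two elements $g'=(g^{1/2}eg^{1/2}-\delta)_+$ and $g''=g^{1/2}(1-e)g^{1/2}$, with $\delta$ very small. Choose a positive contraction $e_n\in\Id(x_n)$ with $\|(1-e_n)p_{g'}\|\le2^{-n}$ for all $g$, and put $e_n$ into $F_m$ for $m>n$. Apply Lemma~\ref{lem:excise}(ii) to each $g'$ and $g''$, and multiply by a scalar slightly below $1$. This gives $\cG_{n+1}$. If the approximations are good enough, then
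$$
\|\phi_{n+1}(a)-\phi_n(a)\|\le3\cdot2^{-n}\quad(a\in F_n),\qquad
\|x_n(1-\phi_{n+1}(e_n))x_n\|\le3\cdot2^{-n}.
$$
So $\phi_n$ converges pointwise to a diagonal ucp map $\phi$, and $\|x_n(1-\phi(e_n))x_n\|\le6\cdot2^{-n}$.

Let $(u_\alpha)$ be an approximate unit of an ideal $I$, and let $x_n\in I$. For each $\epsilon>0$ we eventually have $u_\alpha\ge u_\alpha^{1/2}e_nu_\alpha^{1/2}\ge e_n-\epsilon$. Hence $\limsup_\alpha\|x_n(1-\phi(u_\alpha))x_n\|\le6\cdot2^{-n}$. It follows that $\phi(u_\alpha)x\to x$ for $x\in\Sigma\cap I$, and these elements span a dense subspace of $I$.
\end{proof}

\section{From pureness to tracial semicircular elements}\label{sec:tracial}

We first show that a positive contraction can be replaced by an approximate projection without changing finitely many of its tracial moments.

\begin{lemma}\label{lem:lyapunov}
Let $B$ be unital and pure by traces, $b\in B$ a positive contraction, $Y\subseteq B$ finite and $\epsilon>0$. There is a positive contraction $q\in\her(b)$ with
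$$
\tau(q-q^2)\le\epsilon,\qquad|\tau(y(q-b))|\le\epsilon\qquad(y\in Y,\ \tau\in T_b).
$$
\end{lemma}

\begin{proof}
Put $\eta=\epsilon/4$ and $m=2|Y|+4$. We start from $q=b$ and repeat the following step. Let $\beta=(q-q^2)^{1/2}$ and
$$
Y'=\{\beta y\beta,\ \beta y^*\beta:y\in Y\cup\{1,q\}\},
$$
so that $|Y'|\le m$. By division there is a positive contraction $e\in\her((\beta^2-\eta)_+)$ such that, for all $\tau$,
$$
(m+1)d_\tau(e)\le d_\tau((\beta^2-\eta)_+),\qquad
(m+2)\tau(e)\ge d_\tau((\beta^2-2\eta)_+).
$$
For large $L$, put $r=\big(\beta^2-\eta-L\sum_{z\in Y'}z^*ez\big)_+$. Then $(\beta^2-\eta)_+\precsim r\oplus e^{\oplus m}$, so $d_\tau(e)\le d_\tau(r)$ on $T_b$. Lemma~\ref{lem:compare} gives $v\in\overline{rB}$ with $v^*v\le e$ and $\tau(e-v^*v)\le1/L$ on $T_b$.

We have $p_r\beta^2p_r\ge\eta p_r$, $p_e\beta^2p_e\ge\eta p_e$, and $\|vzp_r\|\le L^{-1/2}$ for $z\in Y'$. Hence, on $T_b$,
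$$
|\tau(zv)|\le L^{-1/2},\qquad|\tau(\beta^2v\beta^2v)|\le L^{-1/2},\qquad\tau(\beta^2v\beta^2v^*)\ge\eta^2\tau(v^*v).
$$
Put $w=\frac12\beta(v+v^*)\beta$ and $q'=q+w$. Since $\pm w\le q-q^2$, the element $q'$ is a positive contraction in $\her(b)$. Let $\kappa=\eta^2/(2m+4)$. As $L\to\infty$ we have, uniformly on $T_b$,
$$
\tau(yw)=o(1)\quad(y\in Y\cup\{1,q\}),\qquad\tau(w^2)\ge\kappa(\tau(\beta^2)-2\eta)-o(1).
$$
Therefore
$$
\tau(q'-q'^2)-2\eta\le(1-\kappa)\big(\tau(q-q^2)-2\eta\big)+o(1).
$$
Fix $N$ with $(1-\kappa)^N\le\eta$ and perform $N$ steps, each with $L$ large enough.
\end{proof}

For the rest of this section, $A$ is separable, unital and pure by traces, and $\phi$ is a diagonal ucp map on $A$. The next lemma provides the increments.

\begin{lemma}\label{lem:increment}
Let $c\in A$ be a positive contraction and let $k_1,\dots,k_l\in A_+$ satisfy $c\precsim k_i^{\oplus K}$ for some $K$. Let $Y,Z_1,\dots,Z_l\subseteq\ell^\infty(A)$ be finite sets such that $\tau(cz)=0$ for $z\in Z_i$ and $\tau\in T_{k_i}^\cU$. Then there is a selfadjoint contraction $u\in\ell^\infty(\her(c))$ with
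$$
\tau(yu)=0,\qquad\tau(yu^2)=\tau(yc),\qquad\tau(yuzu)=0
$$
for all $i$, all $y\in Y$, all $z\in Z_i$ and all $\tau\in T_{k_i}^\cU$.
\end{lemma}

\begin{proof}
We may assume that $Z=\bigcup_iZ_i$ consists of selfadjoint contractions. Let $Q$ be the quotient of $\ell^\infty(\her(c))$ by the common kernel of the bounded traces $T_c^\cU$. These traces include those in $T_{k_i}^\cU$, up to the factor $K$. For $x,x'\in Q$ and $y\in\ell^\infty(A)$, both $\tau(yx)$ and $xyx'\in Q$ are well defined.

Apply Lemma~\ref{lem:lyapunov} coordinatewise. It shows that for a positive contraction $b\in Q$ and finitely many $y$ there is a projection $q\in Q$ with $\tau(yq)=\tau(yb)$ on $T_c^\cU$. If $b\le r$ for a projection $r$, we get $q\le r$ by including $1$ and $r$ among the $y$. Consequently:
\begin{itemize}
\item[$(*)$] for a projection $r\in Q$, a selfadjoint contraction $x\in rQr$ and finitely many $y$, there is a selfadjoint unitary $s\in rQr$ with $\tau(ys)=\tau(yx)$ on $T_c^\cU$.
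\end{itemize}
Choose a projection $p\in Q$ with $\tau(yp)=\tau(yc)$ for $y\in Y\cup Z$. Call a projection $r\le p$ \emph{balanced} if $\tau(zr)=0$ for all $i$, $z\in Z_i$ and $\tau\in T_{k_i}^\cU$. Thus $p$ is balanced.

Fix $i$, $z\in Z_i$ and $0<\epsilon<\frac12$. We claim that a balanced $r$ is a sum of two balanced projections $r_\pm$ such that
\begin{equation}\label{eq:pinch}
\sum_\pm\|r_\pm zr_\pm\|_{2,\tau}^2\le(1-2\epsilon)\|rzr\|_{2,\tau}^2+\epsilon^2\tau(r),\qquad\tau\in T_{k_i}^\cU .
\end{equation}
By $(*)$ there is a selfadjoint unitary $s=e-f$ in $rQr$, where $e+f=r$, with $\tau(s)=\tau(rzr)$ and $\tau(rzrs)=\|rzr\|_{2,\tau}^2$. So $\tau(e)=\tau(f)$ on $T_{k_i}^\cU$. Lift $e,f$ to positive contractions $(e_n),(f_n)$, and apply Lemma~\ref{lem:compare} to $(2f_n-1)_+$, $(2e_n-1)_+$ and $k_i$. This gives a contraction $v\in eQf$ with $\tau(v^*v)=\tau(f)$ on $T_{k_i}^\cU$.

By $(*)$ with $x=0$, there is a selfadjoint unitary $u_0\in eQe$ such that $w_0=u_0v+v^*u_0$ satisfies $\tau(z'w_0)=0$ for all $z'\in Z$. By $(*)$ again, there is a selfadjoint unitary $w\in rQr$ with $\tau(yw)=\tau(yw_0)$ for $y\in Z\cup\{w_0\}$. The projections $r_\pm=(r\pm w)/2$ are balanced. For $\tau\in T_{k_i}^\cU$ we have $\tau(w_0^2)=\tau(r)$, so $\|w-w_0\|_{2,\tau}=0$. Since $w_0$ anticommutes with $s$, it follows that $\|r_\pm sr_\pm\|_{2,\tau}=0$. Hence the left side of \eqref{eq:pinch} is at most $\|rzr-\epsilon s\|_{2,\tau}^2$, which equals the right side. This proves the claim.

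Iterate \eqref{eq:pinch}, and then treat the other pairs $(i,z)$ in turn. Refining a partition can only decrease these sums. We obtain a finite partition $p=\sum_mr_m$ with
$$
\sum_m\|r_mzr_m\|_{2,\tau}^2\le\epsilon\tau(p)\qquad(z\in Z_i,\ \tau\in T_{k_i}^\cU).
$$
By $(*)$, choose successively selfadjoint unitaries $u_m\in r_mQr_m$ such that
$$
\tau(yu_m)=\tau(yu_{m'}zu_m)=\tau(yu_mzu_{m'})=0\qquad(y\in Y,\ z\in Z,\ m'<m).
$$
Then $u=\sum_mu_m$ satisfies $u^2=p$ and $\tau(yu)=0$. Also $|\tau(yuzu)|\le\|y\|\sqrt\epsilon\,\tau(p)$ for $z\in Z_i$ and $\tau\in T_{k_i}^\cU$. Lift $u$ and apply the $\epsilon$-test.
\end{proof}

Below, states and traces are applied to matrices entrywise.

\begin{proposition}\label{prop:walk}
Let $\Lambda,\sigma_1,\dots,\sigma_n$ and $G$ be as in \eqref{eq:G}. Given positive contractions $k_1,\dots,k_l\in A$ and $\epsilon>0$, there are selfadjoint $S_1,\dots,S_n\in A$ such that
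$$
\Big\|\tau\Big(k_i^2\Big(\big(\Lambda-\sum_\nu\sigma_\nu\otimes S_\nu\big)^{-1}-G\Big)\Big)\Big\|<\epsilon\qquad(1\le i\le l,\ \tau\in T_{k_i}).
$$
\end{proposition}

\begin{proof}
Fix a small $\delta>0$. The constants in $O(\cdot)$ depend only on $r$, $n$ and $l$.

\emph{Step 1: parameters.} There are positive contractions $g_1,\dots,g_J$, states $\lambda_j$ and $0<\theta\le1$ such that
\begin{equation}\label{eq:pieces}
\|p_{g_j}(G-\lambda_j(G))p_{g_j}\|\le\delta,\qquad
\Big\|\phi(G)-\theta\sum_j\lambda_j(G)\otimes g_j\Big\|\le\delta,\qquad
\theta\sum_jp_{g_j}\le3 .
\end{equation}
To get the last inequality, take a family of $J_0$ elements from Definition~\ref{def:diagonal} whose sum is at most $2$, and put $\theta=1/J_0$. Write each member $g$ as $\theta\sum_{m\ge0}\min\{1,(g/\theta-m)_+\}$. The supports of these summands add up to at most $g/\theta+1$.

Put $\kappa=n(2^l+1)J$ and choose $N$ with $\kappa^3\le\delta\sqrt N$. Choose a polynomial $\psi$, of degree $D$ say, such that $\|X^{-1}-\psi(X)\|\le\delta/(N\kappa)$ for every operator $X$ with
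$$
\im X\ge\tfrac12,\qquad\|X\|\le\|\Lambda\|+2n+\kappa\sqrt N .
$$
A truncated Neumann series will do, since $\|1-X/(\ii L)\|$ is bounded away from $1$ for a large constant $L$. Put $M=N(D+1)$.

\emph{Step 2: windows.} A trace in $T_{k_i}$ may be infinite on $g_j$, so we cut $g_j$ along the ideals $\Id(k_i)$. Let $\chi_0,\dots,\chi_M$ be the piecewise linear partition of unity on $[0,1]$ with $\chi_a(a/M)=1$. Choose $e_1,\dots,e_l$ successively, with $e_i$ far out in a quasicentral approximate unit of $\Id(k_i)$. For $\beta=(j,\alpha)$ with $\alpha\in\{0,\dots,M\}^l$, put
$$
\xi_\beta=g_j^{1/2}\chi_{\alpha_1}^{1/2}(e_1)\cdots\chi_{\alpha_l}^{1/2}(e_l),\qquad
c_\beta=(\xi_\beta\xi_\beta^*-\delta')_+,\qquad
c_\beta'=\min\{1,\xi_\beta\xi_\beta^*/\delta'\},
$$
where $\delta'=\delta/(J(M+1)^l)$. We call $c_\beta$ a \emph{window} of \emph{$i$-level} $\alpha_i$. For each $i$ we add the window $c=(k_i-\delta)_+^2$, with $c'=\min\{1,k_i/\delta\}$. It has $i$-level $M+1$ and no other levels. Every window satisfies $c'c=c$, and the following hold.
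\begin{enumerate}[(a)]
\item We have $c_{j,\alpha}\in\her(g_j)$ and $0\le g_j-\sum_\alpha c_{j,\alpha}\le\delta/J$.
\item A window of positive $i$-level is Cuntz below a finite multiple of $k_i$.
\item If the $i$-levels of two windows $c_1,c_2$ differ by at least $2$, then $\|c_1'ac_2'\|\le\gamma$ for every product $a$ of at most $D$ entries of $\Lambda$ and $\Gamma$, including $a=1$.
\end{enumerate}
Here $\gamma>0$ is as small as we like, since the $e_i$ are chosen last.

Let $u_\beta\in\ell^\infty(\her(c_\beta))$ be selfadjoint contractions. For fixed $j$ they fall into $2^l$ almost orthogonal classes, according to the parities of the $\alpha_i$. So for small $\gamma$,
\begin{equation}\label{eq:colours}
\Big\|\sum_\alpha u_{j,\alpha}\Big\|\le2^l+1,\qquad\Big\|\theta\sum_\beta u_\beta^2\Big\|\le3(2^l+1),
\end{equation}
and the same bounds hold for subsums.

\emph{Step 3: the increments.} We construct selfadjoint $S_\nu^{(m)}\in\ell^\infty(A)$ for $0\le m\le N$, with $S_\nu^{(0)}=0$. Write
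$$
R_m=\Big(\Lambda-(1-\tfrac mN)\Gamma-\sum_\nu\sigma_\nu\otimes S_\nu^{(m)}\Big)^{-1}.
$$
Then $\|R_m\|\le2$ and $R_0=G$. We maintain the following assertion, starting with $\rho_0=0$.
\begin{itemize}
\item[$(H_m)$] For each $i$ and each window $c$ of $i$-level greater than $m(D+1)$, there is $Z\in M_r(\ell^\infty(A))$ with $\|Z\|\le\rho_m$ and $\tau(c(R_m-G-Z))=0$ on $T_{k_i}^\cU$.
\end{itemize}
Assume $(H_{m-1})$ and write $R=R_{m-1}$. Call $\beta$ \emph{$i$-good} if $\alpha_i>(m-1)(D+1)$, and in that case let $Z_{\beta,i}$ be given by $(H_{m-1})$.

Choose $u_{\nu\beta}\in\ell^\infty(\her(c_\beta))$ one at a time by Lemma~\ref{lem:increment}. We use those $k_i$ for which $\beta$ is $i$-good, and we take for $Z_i$ the entries of $R-G-Z_{\beta,i}$. If there is no such $i$, put $u_{\nu\beta}=0$. The set $Y$ consists of the elements $y=xcx'$, $yu'x''$ and $x''u'y$. Here $c$ is a window, $x,x',x''$ are entries of $R$, and $u'$ is an element already chosen in this step. Put
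$$
S_\nu^{(m)}=S_\nu^{(m-1)}+\sqrt{\theta/N}\sum_\beta u_{\nu\beta},\qquad
w=\sqrt\theta\sum_{\nu,\beta}\sigma_\nu\otimes u_{\nu\beta}.
$$
By \eqref{eq:colours}, $\|w\|\le\kappa$. The resolvent identity and the choice of $N$ give
\begin{equation}\label{eq:ito}
R_m-R=N^{-1/2}RwR+N^{-1}R(wRw-\Gamma)R+O(\delta/N).
\end{equation}

\emph{Step 4: proof of $(H_m)$.} Fix $i$ and a window $c$ of $i$-level greater than $m(D+1)$. Write $x\equiv x'$ if $\tau(c(x-x'))=0$ on $T_{k_i}^\cU$. Note that $x\equiv c'xc'$. By \eqref{eq:pieces} and (a),
$$
\Gamma=\theta\sum_{\nu,\beta}\sigma_\nu\lambda_j(G)\sigma_\nu\otimes c_\beta+O(\delta),
$$
where $j$ denotes the first component of $\beta$. Split this sum as $\Gamma_+ +\Gamma_-$, and split $w=w_+ +w_-$, where $+$ collects the $i$-good indices.

Replace $R$ by $\psi(R^{-1})$ and expand. Each resulting word contains at most $D$ increments. So every word joining $c'$ to a window that is not $i$-good contains a jump of at least two levels, and is small by (c). The number of words does not depend on $\gamma$. Hence, for small $\gamma$,
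$$
\|c'Rw_-\|,\ \|w_-Rc'\|\le2\delta/N,\qquad\|c'R\Gamma_-\|=O(\delta).
$$
Thus, up to $\equiv$, formula \eqref{eq:ito} holds with $w_+,\Gamma_+$ in place of $w,\Gamma$.

By the choice of the $u_{\nu\beta}$ we have $Rw_+R\equiv0$, and the terms of $Rw_+Rw_+R$ involving two different increments are $\equiv0$. In the remaining terms we may replace $u_{\nu\beta}Ru_{\nu\beta}$ by $u_{\nu\beta}(G+Z_{\beta,i})u_{\nu\beta}$, and $u_{\nu\beta}^2$ by $c_\beta$. Therefore
$$
R(w_+Rw_+-\Gamma_+)R\equiv R\Big(\theta\sum_\nu\sum_{\beta\ i\text{-good}}\sigma_\nu u_{\nu\beta}\big(G-\lambda_j(G)+Z_{\beta,i}\big)u_{\nu\beta}\sigma_\nu\Big)R .
$$
By \eqref{eq:pieces} and \eqref{eq:colours}, the right side has norm $O(\delta+\rho_{m-1})$. So $(H_m)$ holds with $\rho_m=\rho_{m-1}+O((\delta+\rho_{m-1})/N)$.

It follows that $\rho_N=O(\delta)$. Apply $(H_N)$ to the windows $(k_i-\delta)_+^2$. This gives $\|\tau(k_i^2(R_N-G))\|=O(\delta)$ on $T_{k_i}^\cU$. For small $\delta$, a suitable coordinate of $(S_\nu^{(N)})_\nu$ is as required.
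\end{proof}

Following \cite{selfless2}, we record the result in terms of the relative cone
$$
\cD=\{f\in C([0,1],C):f(1)\in A\}.
$$
Let $t\in\cD$ be the coordinate function, and regard $A$ as the constant functions.

\begin{theorem}\label{thm:cone}
There is a *-homomorphism $\Theta\colon\cD\to A^\cU$ fixing $A$ such that $h=\Theta(t)$ satisfies $\tau(khk)=0$ for all $k\in A_+$ and $\tau\in T_k^\cU$.
\end{theorem}

\begin{proof}
Let $a_0,\dots,a_d\in A$ have norm at most $\frac12$. Consider the matrices, indexed by $0,\dots,d+1$,
$$
\Lambda=\ii-\sum_{m=0}^de_{m,m+1}\otimes a_m,\qquad
\sum_\nu\sigma_\nu\otimes S_\nu=\operatorname{diag}(0,\pm S_{\nu_1},\dots,\pm S_{\nu_d},0).
$$
The upper right entry of the corresponding resolvent is
$$
-a_0(\ii\mp S_{\nu_1})^{-1}a_1\cdots(\ii\mp S_{\nu_d})^{-1}a_d .
$$
Apply Proposition~\ref{prop:walk} to direct sums of such matrices. We obtain selfadjoint $S_{\nu,m}\in A$ such that the elements $\rho_\nu=((\ii-S_{\nu,m})^{-1})_m$ of $A^\cU$ have the following property. For every *-polynomial $W$ with coefficients in $A$,
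$$
\tau\big(kW(\rho_1,\rho_2,\dots)k\big)=\tau\big(kE(W((\ii-s_1)^{-1},(\ii-s_2)^{-1},\dots))k\big)
\qquad(k\in\Sigma,\ \tau\in T_k^\cU).
$$
Put $x_\nu=f(\rho_\nu)$, where $f\colon\C\to[-2,2]$ is continuous and $f((\ii-y)^{-1})=y$ for $y\in[-2,2]$.

Let $L$ be the full unital free product of $A$ with countably many copies of $C[-2,2]$. Let $\pi_x\colon L\to A^\cU$ and $\pi_s\colon L\to C$ fix $A$ and send the generators to $x_\nu$ and $s_\nu$, respectively. By continuity, $\tau(k\pi_x(z)k)=\tau(kE(\pi_s(z))k)$ for all $z\in L$, and this vanishes for $z\in I=\ker\pi_s$.

A quasicentral approximate unit of $I$ and the $\epsilon$-test now give a positive contraction $h\in A^\cU$ that commutes with $\pi_x(L)$, acts as a unit on $\pi_x(I)$, and satisfies $\tau(khk)=0$ for $k\in\Sigma$ and $\tau\in T_k^\cU$. This extends to all $k\in A_+$ by the choice of $\Sigma$, since $k\precsim g$ implies $T_g\subseteq T_k$. The *-homomorphism $C([0,1])\otimes L\to A^\cU$ given by $f\otimes z\mapsto f(h)\pi_x(z)$ kills $C_0([0,1))\otimes I$. Its restriction to the functions with value in $A$ at $1$ therefore factors through $\cD$.
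\end{proof}

\section{From pureness to separation}\label{sec:separation}

In this section $B$ is unital and pure by traces. The first lemma says that one can avoid four given elements simultaneously in all relevant primitive quotients.

\begin{lemma}\label{lem:avoid}
Let $x\in B_+$, $z_1,\dots,z_4\in B$ and $0<\alpha<s$. Let $\mathcal P$ be the set of primitive ideals $P$ with $\|x+P\|\ge s$. There are contractions $w_1,\dots,w_4\in\her((x-\alpha)_+)$ such that no $P\in\mathcal P$ contains all four elements $z_i-w_i$.
\end{lemma}

\begin{proof}
Fix $\alpha<\alpha_1<\alpha_2<s$. Let $f$ and $h$ be the ramps of $x$ that rise linearly from $0$ to $1$ on $[\alpha,\alpha_1]$ and on $[\alpha_1,\alpha_2]$, respectively. Let $I=\Id((x-\alpha_2)_+)$; no $P\in\mathcal P$ contains $I$. Consider the set
$$
\mathcal R=\big\{(1-f)z_i,\ (z_i^*z_j-\delta_{ij}f^2)y:\ i,j\in\{2,3\},\ y\in I\big\},
$$
and let $\mathcal P_0=\{P\in\mathcal P:\mathcal R\subseteq P\}$.

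\emph{Choice of $w_4$.} We find $w_4$ with $z_4-w_4\notin P$ for all $P\in\mathcal P_0$. If $\mathcal P_0$ is empty, take $w_4=0$. Otherwise work in $\bar B=B/\bigcap_{P\in\mathcal P_0}P$. Primitive ideals are prime, so in $\bar B$ we have $fz_i=z_i$ and $z_i^*z_j=\delta_{ij}f^2$ for $i,j\in\{2,3\}$. Hence $V=z_2+(1-f^2)^{1/2}$ is an isometry, and $q=1-VV^*$ is a projection in $\her(f)$. Since $qz_3=z_3$, the projection $q$ lies in no $P\in\mathcal P_0$.

Let $c$ be the real part of $qz_4q$. By \eqref{eq:slots} there are $y\in\her((c-\frac14)_+)$ with $y^2=0$ and $\delta>0$ such that $(c-\frac12)_+\in\Id(r)$, where $r=(y^*y-\delta)_+$. Put $w=(q-y^*y/\delta)_+$. For $P\in\mathcal P_0$ we have $\|w+P\|=1$. Indeed, $w=q$ modulo $P$ if $y\in P$, and in any case $wy=y$. If $z_4-w\in P$, then $c=w$ modulo $P$, so $r\notin P$. This is impossible, because $rwr=0$ while $rcr\ge r^2/4$. Lift $w$ to a contraction $w_4\in\her(f)\subseteq B$.

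By compactness of $\mathcal P$, there are a finite set $\mathcal R_0\subseteq\mathcal R$ and $\eta>0$ with the following property: each $P\in\mathcal P$ containing $z_4-w_4$ satisfies $\|r+P\|>\eta$ for some $r\in\mathcal R_0$. So it remains to choose $w_1,w_2,w_3$ such that $\|r+P\|\le\eta$ for all $r\in\mathcal R_0$ whenever $P$ contains $z_1-w_1$, $z_2-w_2$ and $z_3-w_3$.

\emph{Choice of $w_1$.} Choose a positive contraction $e\in I$ with $e\precsim(x-\alpha_2)_+^{\oplus n}$ for some $n$, such that $\|f(1-e)fy\|<\eta/2$ for the finitely many $y\in I$ occurring in $\mathcal R_0$. Let $w_1\in\her(h)$ be given by Lemma~\ref{lem:lyapunov} for $b=h/2$, $Y=\{1,z_1,h\}$ and $\epsilon=1/(64n)$. Put $I_1=\Id(z_1-w_1)$. If $\tau\in T_h$ vanishes on $I_1$, then, with errors adding up to at most $4\epsilon$,
$$
\tfrac12\tau(h)\approx\tau(w_1)\approx\tau(w_1^2)=\tau(z_1w_1)\approx\tfrac12\tau(z_1h)=\tfrac12\tau(w_1h)\approx\tfrac14\tau(h^2).
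$$
So $\tau(h)\le16\epsilon$. Since $d_\tau((x-\alpha_2)_+)\le\tau(h)$, every trace on $B/I_1$ satisfies $2d_\tau(fef)\le\frac12d_\tau(h)$. Hence $(fef)^{\oplus2}\precsim h$ in $B/I_1$.

\emph{Choice of $w_2,w_3$.} For any $\delta'>0$ we obtain $\bar w_2,\bar w_3\in\overline{h(B/I_1)}$ with $\bar w_i^*\bar w_j=\delta_{ij}(fef-\delta')_+$. These are contractions in $\her(f)$, and $f\bar w_i=\bar w_i$. For small $\delta'$, contractive lifts $w_2,w_3\in\her(f)$ have the required property.
\end{proof}

Let $a,a'\in B$ be positive contractions. We say that $a'$ \emph{refines} $a$ if $a'\in\her(a)$ and $\|\pi(a')\|=1$ for every irreducible representation $\pi$ with $\|\pi(a)\|=1$. This relation is transitive. If $c\in\her(a)_+$ is nonzero in all such representations, then by compactness some ramp of $c$ refines $a$.

\begin{theorem}\label{thm:separation}
Let $a,b\in B$ be positive contractions, $d\in B$ and $\epsilon>0$. There are refinements $a'$ of $a$ and $b'$ of $b$ with $\|p_{a'}dp_{b'}\|<\epsilon$.
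\end{theorem}

\begin{proof}
We first assume that $\|p_adp_b\|\le1$, and find refinements with $\|p_{a'}dp_{b'}\|<1$.

By \eqref{eq:slots} and functional calculus, there are $v_0,\dots,v_4\in\her(a)$ and positive contractions $e,e',e''$ such that $e$ refines $a$ and
$$
e'e=e,\qquad e''e'=e',\qquad v_i^*v_j=\delta_{ij}e''.
$$
Put $y_0=e'v_0^*db$ and $x=y_0y_0^*\in\her(e')$. For $1\le i\le4$ put $z_i=v_i^*db\,y_0^*\max\{x,\frac1{10}\}^{-1}$. Let $w_1,\dots,w_4$ be given by Lemma~\ref{lem:avoid} with $\alpha=\frac1{10}$ and $s=\frac15$. Set
$$
Z=\Big(v_0+\sum_{i=1}^4v_iw_i\Big)e,\qquad g=\min\{1,ZZ^*\},\qquad c=b^2-bd^*g^2db .
$$
Since $Z^*Z\ge e^2$, the element $g$ refines $a$. Also $0\le c\le b^2$.

Let $\pi$ be irreducible with $\|\pi(b)\|=1$, and suppose that $\pi(c)=0$. We work in $\pi$, extended to $B^{**}$. For a vector $\xi$ put $\zeta=p_adb\xi$. Then $\|g\zeta\|=\|b\xi\|\ge\|\zeta\|$. So $\|\zeta\|=\|b\xi\|$ and $g\zeta=\zeta$, whence $\zeta$ lies in the closed range of $Z$. Every vector $\zeta$ in that range satisfies
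$$
e'v_0^*\zeta=v_0^*\zeta,\qquad v_i^*\zeta=w_iv_0^*\zeta,\qquad\|\zeta\|^2\le5\|v_0^*\zeta\|^2 .
$$
Thus $\pi(v_i^*db)=\pi(w_iy_0)$ and $\|\pi(x)\|\ge\frac15$. It follows that $\pi(z_i)=\pi(w_i)$ for all $i$, contrary to the choice of the $w_i$.

By compactness, there is $0<\delta<1$ such that $\|\pi(c)\|>\delta$ whenever $\pi$ is irreducible and $\|\pi(b)\|=1$. So some ramp $b'$ of $b(c-\delta)_+b$ refines $b$. For $\xi$ under the support of $(c-\delta)_+$ we have $\|gdb\xi\|^2\le(1-\delta)\|b\xi\|^2$. Hence $\|gdp_{b'}\|^2\le1-\delta$. Let $a'$ be the ramp of $g$ rising on $[1-\delta/2,1]$. Then
$$
\|p_{a'}dp_{b'}\|\le\frac{(1-\delta)^{1/2}}{1-\delta/2}<1 .
$$

In general, let $\theta$ be the infimum of $\|p_{a'}dp_{b'}\|$ over all refinements, and suppose that $\theta>0$. Choose refinements $a_n,b_n$ with $\theta_n=\|p_{a_n}dp_{b_n}\|\to\theta$. Apply the first part in $\ell^\infty(B)$ to $(a_n)$, $(b_n)$ and $(d/\theta_n)$. The coordinates of the resulting elements are refinements $a_n',b_n'$ of $a_n,b_n$ with $\|p_{a_n'}dp_{b_n'}\|\le\gamma\theta_n$, for a fixed $\gamma<1$. For large $n$ this contradicts the definition of $\theta$.
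\end{proof}

\section{From separation to weak selflessness}

Let $A$ be separable, unital and pure by traces. Let $\phi$ be a diagonal ucp map preserving approximate units of ideals, and let $\Theta$ and $h$ be as in Theorem~\ref{thm:cone}. We also write $E\colon\cD\to C([0,1],A)$ for the pointwise expectation.

\begin{lemma}\label{lem:absorb}
There are $v_1,v_2,\dots\in A^\cU$ such that
$$
v_\mu^*av_\nu=\delta_{\mu\nu}h\phi(a),\qquad v_\mu^*\Theta(f)v_\nu=0
$$
for all $a\in A$ and all $f\in\cD$ with $E(f)=0$.
\end{lemma}

\begin{proof}
By the $\epsilon$-test it suffices to meet these conditions up to a constant multiple of $\epsilon<1$, for $\mu,\nu\le n$ and for finite sets of contractions $F\subseteq A$ and $F'\subseteq\ker E$, with $1\in F$. Take $g_1,\dots,g_J$ and $\lambda_j$ from Definition~\ref{def:diagonal}. Then $\sum_jg_j\le2$. Put $\delta=\epsilon/J$.

\emph{Step 1: local excision.} Let $\pi$ be an irreducible representation of $A^\cU$ with $\pi(g_j)\ne0$. We find $b\in\her(g_j)_+\subseteq A^\cU$ such that
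\begin{equation}\label{eq:local}
\pi(b)\ne0,\qquad\|p_b\Theta(f)p_b\|\le2\epsilon\quad(f\in F').
\end{equation}
Choose a primitive ideal of $\cD$ that contains $\ker(\pi\Theta)$ but not $g_j$. It is the preimage of an ideal $I$ under evaluation at some $t_0\in[0,1]$. Here $I$ is an ideal of $C$ if $t_0<1$, and of $A$ if $t_0=1$. In both cases $E(I)\subseteq I$, by \eqref{eq:ideals}. Choose a ramp $g'$ of $g_j$ and a state $\omega_0$ of $A$ with $\omega_0(g')=1$ and $\omega_0(I\cap A)=0$. The state $f\mapsto\omega_0(E(f(t_0)))$ vanishes on $\ker(\pi\Theta)$. So it induces a state on $\pi\Theta(\cD)$, which we extend to a state $\omega$ on $\pi(A^\cU)$. Then $\omega(\pi(g'))=1$, and $\omega$ vanishes on $\pi\Theta(F')$.

Since $A^\cU$ is pure, $\pi(A^\cU)$ contains no nonzero compact operator. By Glimm's lemma \cite[11.2.1]{Dixmier}, $\omega$ is a weak* limit of vector states. Hence there is a unit vector in the range of $\pi(g')$ whose state has modulus less than $\epsilon$ on $\Theta(F')$. Lemma~\ref{lem:excise}(i), applied to this pure state, gives \eqref{eq:local}.

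\emph{Step 2: separation.} By compactness, and after passing to ramps, we obtain finitely many positive contractions $b_{ji}\in\her(g_j)$ satisfying the estimate in \eqref{eq:local}, such that $\|\pi(g_j)\|\ge\delta$ implies $\|\pi(b_{ji})\|=1$ for some $i$. Take one copy of this family for each $\nu\le n$. Apply Theorem~\ref{thm:separation} in $A^\cU$ repeatedly. This yields refinements $b_{\nu ji}$ of $b_{ji}$ such that
\begin{equation}\label{eq:cross}
\|p_bdp_{b'}\|\le\epsilon'\qquad(d\in F\cup\Theta(F'))
\end{equation}
whenever $b$ and $b'$ are members with different indices $(\nu,j,i)$. We take $\epsilon'$ to be $\epsilon$ divided by the square of the number of indices.

\emph{Step 3: comparison.} Fix $\nu$ and $j$, and let $b=\bigoplus_ib_{\nu ji}$. The ideal generated by the $b_{\nu ji}$ contains $(g_j-\delta)_+$, so $(g_j-2\delta)_+\precsim b^{\oplus K}$ for some $K$. Put $g=(g_j-3\delta)_+$ and represent $h$ by positive contractions $h_m$. By Theorem~\ref{thm:cone}, for $\cU$-almost all $m$ and all traces $\tau$ on $A$,
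$$
d_\tau\big((g^{1/2}h_mg^{1/2}-\delta)_+\big)\le\delta^{-1}\tau(g^{1/2}h_mg^{1/2})\le\frac{d_\tau(g)}{2(K+1)} .
$$
Strict comparison by traces, applied coordinatewise, gives
$$
(hg-2\delta)_+^{\oplus(K+1)}\precsim(g_j-2\delta)_+\precsim b^{\oplus K}\qquad\text{in }A^\cU .
$$
By almost unperforation, $(hg-2\delta)_+\precsim b$. So there are $v_{\nu ji}\in\overline{b_{\nu ji}A^\cU}$ with $\sum_iv_{\nu ji}^*v_{\nu ji}=(hg-3\delta)_+$. This element is at most $g_j$ and lies within $6\delta$ of $hg_j$.

Put $v_\nu=\sum_{j,i}v_{\nu ji}$. By \eqref{eq:cross}, the terms with different indices contribute at most $2\epsilon$ to $v_\mu^*dv_\nu$. For $d=\Theta(f)$, the other terms contribute at most $4\epsilon$, by \eqref{eq:local}. For $d=a\in F$ and $\mu=\nu$, their sum is within $8\epsilon$ of $h\sum_j\lambda_j(a)g_j$, because $g_j$ excises $\lambda_j$. The latter is within $\epsilon$ of $h\phi(a)$.
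\end{proof}

The next lemma is a variant of Part~III of \cite{selfless2}. Since we do not know that $v_\nu^*\Theta(\cD)v_\nu$ lies in $\Theta(\cD)$, we argue by dilation.

\begin{lemma}\label{lem:repair}
There is a *-homomorphism $C\to A^\cU$ fixing $A$ such that
$$
s_\nu\longmapsto\Theta((1-t)^{1/2}s_\nu)+v_\nu+v_\nu^* .
$$
\end{lemma}

\begin{proof}
Represent $A^\cU$ faithfully and unitally on a Hilbert space $H$. Let
$$
\widetilde\cD=\{f\in C([0,1],\cT):f(1)\in A\},\qquad L_\nu=(1-t)^{1/2}\ell_\nu\in\widetilde\cD .
$$
Let $H_0$ be the closed span of the spaces $\Theta(C([0,1],A))v_\nu H$. By Lemma~\ref{lem:absorb}, $\Theta(f)$ and $\Theta(E(f))$ have the same compression to $H_0$. Hence $H_1=\overline{\Theta(\cD)H_0}$ is the interior tensor product $L^2(\cD,E)\otimes H_0$. The vacuum is cyclic for $C$, so $L^2(\cD,E)=L^2(\widetilde\cD,E)$. Thus the action of $\cD$ on $H_1$ extends to $\widetilde\cD$, and $L_\nu^*$ kills $H_0$ because $E(L_\nu L_\nu^*)=0$. The action of $\cD$ on $H\ominus H_1$ is a direct summand of the restriction of some representation of $\widetilde\cD$.

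Altogether we have a representation $\widetilde\Theta$ of $\widetilde\cD$ on a space $\widetilde H=H\oplus H'$. Its restriction to $\cD$ is reduced by $H$ and equals $\Theta$ there, and $\widetilde\Theta(L_\mu)^*av_\nu=0$ for $a\in A$. Extend $v_\nu$ by zero on $H'$ and put $W_\nu=\widetilde\Theta(L_\nu)+v_\nu$. Then
$$
W_\mu^*aW_\nu=\delta_{\mu\nu}\phi(a)(1-\Delta),
$$
where $\Delta$ is zero on $H$ and equals $\widetilde\Theta(t)$ on $H'$. Note that $\Delta$ commutes with $A$.

Let $P$ be the projection of $\cF\otimes_A\widetilde H$ onto the vacuum summand $\widetilde H$. The operators
$$
\widetilde W_\nu=W_\nu P+\ell_\nu(\Delta^{1/2}P+1-P)
$$
satisfy \eqref{eq:toeplitz}, so they define a representation of $\cT$. The subspace $H$ is invariant under $A$ and under $\widetilde W_\nu+\widetilde W_\nu^*$, which acts there as $\Theta((1-t)^{1/2}s_\nu)+v_\nu+v_\nu^*$. Restricting the representation of $C$ to $H$ proves the lemma.
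\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:repair} proves (i)$\Rightarrow$(iii). Proposition~\ref{prop:exists} gives (iii)$\Rightarrow$(ii). The implication (ii)$\Rightarrow$(i) is \cite[Theorem~1.1]{GR}.
\end{proof}

\section{Ideals and tensor products}

Represent $\cO_2$ unitally on $\ell^2$. For a C*-algebra $D$ with unitization $D^\sim$, put
$$
\widehat D=D\otimes\cK+1\otimes\cO_2\subseteq D^\sim\otimes B(\ell^2).
$$
This is a unital extension of $\cO_2$ by $D\otimes\cK$. Fix isometries $w_1,w_2,\dots\in\cO_2$ with orthogonal ranges. Then
\begin{equation}\label{eq:unit}
b\in\widehat D_+\setminus(D\otimes\cK)\quad\Longrightarrow\quad1=x^*bx\ \text{ for some }x\in\widehat D .
\end{equation}
Indeed, $\cO_2$ is simple and purely infinite, so $y^*by=1+k$ for some $y\in\widehat D$ and $k\in D\otimes\cK$. Since $w_n^*kw_n\to0$, the element $w_n^*y^*byw_n$ is invertible for large $n$.

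\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $\omega$ be a pure state of $\widehat D$ vanishing on $D\otimes\cK$, and put $\phi=\omega(\cdot)1$. By Lemma~\ref{lem:excise}(i), $\omega$ is excised on any given $(F,\epsilon)$ by some $b\notin D\otimes\cK$. With $x$ as in \eqref{eq:unit}, the isometries $b^{1/2}xw_\nu$ satisfy \eqref{eq:toeplitz} on $F$ up to $\epsilon$. By separability, \eqref{eq:toeplitz} has an exact solution in $\widehat D^\cU$. So $\phi$ is weakly selfless.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tensor}]
Pureness by traces passes to ideals, so we may assume that $B$ is unital.

Suppose first that $A$ is separable and unital, and take $\phi$ from Theorem~\ref{thm:main}(ii), with $\phi$ diagonal. Let $\Phi=\phi\otimes\mathrm{id}_B$. The elements $\ell_\nu\otimes1\in\cT\otimes B$ satisfy \eqref{eq:toeplitz} for $\Phi$, so the semicircular algebra of $\Phi$ maps into $C\otimes B$. Exactness of $B$ gives *-homomorphisms
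$$
C\otimes B\to A^\cU\otimes B\to(A\otimes B)^\cU .
$$
Thus $\Phi$ is weakly selfless.

The map $\Phi$ is approximately inner, so it leaves each ideal $L$ of $A\otimes B$ invariant. Since $B$ is exact, $L$ is the closed span of the ideals $I\otimes J$ that it contains \cite[Propositions~2.16 and~2.17]{BK}. Let $x\in I\otimes J\subseteq L$ and $\epsilon>0$. There are positive contractions $e\in I$ and $f\in J$ with $\|x^*(1-\phi(e)\otimes f)x\|<\epsilon$. An approximate unit $(u_\alpha)$ of $L$ eventually dominates $e\otimes f-\epsilon$. Hence $\Phi(u_\alpha)x\to x$. So $\Phi$ preserves approximate units of ideals, and $A\otimes B$ is pure by traces by \cite[Theorem~1.1]{GR}.

Next let $A$ be separable but not necessarily unital. The algebra $\widehat A$ is pure, because pureness passes to extensions \cite{PTV}. Let $\tau$ be a nonzero lower semicontinuous $2$-quasitrace on $\widehat A$. It is additive on $A\otimes\cK$. It is infinite on positive elements outside this ideal, by \eqref{eq:unit} and proper infiniteness of the unit. So $\tau$ is a trace. By the first case, $\widehat A\otimes B$ is pure by traces. Hence so are its ideal $A\otimes\cK\otimes B$ and the algebra $A\otimes B$.

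Finally, let $A$ be arbitrary. By the usual closing-off argument (see \cite[Section~3]{PTV}), each separable subalgebra of $A$ lies in a separable pure subalgebra $A_0$ for which $\Cu(A_0)\to\Cu(A)$ is an order embedding. Traces on $A$ restrict to $A_0$, so $A_0$ has strict comparison by traces. Thus every countable subset of $A\otimes B$ lies in a subalgebra $A_0\otimes B$ that is pure by traces. Each instance of almost unperforation, almost divisibility or additivity of a quasitrace involves only countably many elements. So $A\otimes B$ is pure by traces.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAP} C.~Akemann, J.~Anderson, G.~Pedersen, \emph{Excising states of C*-algebras}, Canad. J. Math. 38 (1986).

\bibitem{APT} R.~Antoine, F.~Perera, H.~Thiel, \emph{Tensor products and regularity properties of Cuntz semigroups}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem{BK} E.~Blanchard, E.~Kirchberg, \emph{Non-simple purely infinite C*-algebras: the Hausdorff case}, J. Funct. Anal. 207 (2004).

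\bibitem{Dixmier} J.~Dixmier, \emph{C*-algebras}, North-Holland, 1977.

\bibitem{ERS} G.~Elliott, L.~Robert, L.~Santiago, \emph{The cone of lower semicontinuous traces on a C*-algebra}, Amer. J. Math. 133 (2011).

\bibitem{EHSSTW} S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis, S.~White, \emph{Regular simple nuclear C*-algebras}, arXiv:2610.09390.

\bibitem{GJKEPR} D.~Gao, M.~Junge, S.~Kunnawalkam Elayavalli, G.~Patchell, L.~Robert, \emph{Selfless C*-correspondences, operator valued C*-probability spaces and completely positive maps}, arXiv:2607.20361.

\bibitem{Gould} M.~Gould, \emph{The selfless dichotomy}, arXiv:2606.09654.

\bibitem{GR} M.~Gould, L.~Robert, \emph{Regularity and selfless cp maps}, arXiv:2610.34000.

\bibitem{Haagerup} U.~Haagerup, \emph{Quasitraces on exact C*-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

\bibitem{HRS} J.~W.~Helton, R.~Rashidi Far, R.~Speicher, \emph{Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints}, Int. Math. Res. Not. (2007).

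\bibitem{Kirchberg} E.~Kirchberg, \emph{Central sequences in C*-algebras and strongly purely infinite algebras}, Abel Symp. 1, Springer, 2006.

\bibitem{KS} E.~Kirchberg, A.~Sierakowski, \emph{Filling families and strong pure infiniteness}, preprint, 2015.

\bibitem{OAIq} OpenAI, \emph{A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness}, preprint, 2026, github.com/openai/math.

\bibitem{OAI} OpenAI, \emph{Weak pure infiniteness and $\cO_\infty$ absorption}, preprint, 2026, github.com/openai/math.

\bibitem{Ozawa} N.~Ozawa, \emph{Proximality and selflessness for group C*-algebras}, preprint, 2025.

\bibitem{PTV} F.~Perera, H.~Thiel, E.~Vilalta, \emph{Extensions of pure C*-algebras}, arXiv:2506.10529.

\bibitem{Popa} S.~Popa, \emph{Free-independent sequences in type $\mathrm{II}_1$ factors and related von Neumann algebras}, Ast\'erisque 232 (1995).

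\bibitem{selfless} L.~Robert, \emph{Selfless C*-algebras}, Adv. Math. 478 (2025).

\bibitem{selfless2} L.~Robert, \emph{Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem{SV} A.~Seth, E.~Vilalta, \emph{Continuous functions over a pure C*-algebra}, arXiv:2602.14809.

\bibitem{vSW} P.~von Soosten, S.~Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019).

\bibitem{Thiel} H.~Thiel, \emph{Ranks of operators and pureness of C*-algebras}, arXiv:2610.06761.

\end{thebibliography}

\end{document}
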